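\documentclass[]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[letterpaper]{geometry}
\usepackage[]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sgn}{Sgn}

\title{Bulk Limits of the Correlation Functions of Macdonald Measures at Fixed $q$ and $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The correlation functions of a large Schur measure converge in the bulk to those of the discrete sine process. We prove the corresponding statement for Macdonald measures with two complex conjugate specializations, for all fixed $q, t \in [0, 1)$, including the Hall-Littlewood and $q$-Whittaker cases. The limit is a translation invariant $(q,t)$-deformation of the discrete sine process. It depends on the specialization and on the location only through a subset of the unit circle, which is found from an explicit integral equation. We also obtain bulk limits for the $(q,t)$-Plancherel measure of fixed size and for Macdonald processes with Plancherel specializations. The proof transports the Macdonald measure to a Schur measure along a flow in $(q,t)$.
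\end{abstract}

\section{Introduction}

\subsection{Background and Results}

Let $\mathbb{Y}$ be the set of partitions $\lambda = (\lambda_1 \ge \lambda_2 \ge \cdots)$, and write $|\lambda| = \sum_i \lambda_i$. We encode $\lambda$ by the particle configuration $\mathcal{X}(\lambda) = \{ \lambda_i - i : i \ge 1 \} \subset \Z$. Fix $q, t \in [0, 1)$, let $P_\lambda$ and $Q_\lambda$ be the Macdonald symmetric functions \cite{Mac}, and set
\[
\kappa_n = \kappa_{-n} = \frac{1 - t^n}{1 - q^n} \quad (n \ge 1), \qquad \kappa_0 = 1.
\]

Let $N > 0$, and let $v = (v_1, v_2, \ldots)$ be a complex sequence that decays faster than any power. Let $X$ be the specialization with power sums $p_n(X) = N v_n$. By the Cauchy identity,
\[
\textbf{MM}_{N, v} (\lambda) = P_\lambda (X) \overline{Q_\lambda (X)} \exp \Big( - N^2 \sum_{n \ge 1} \frac{\kappa_n |v_n|^2}{n} \Big)
\]
is a probability measure on $\mathbb{Y}$, called a \emph{Macdonald measure} \cite{BC}. The choice $v_n = a^n$ gives the weights $P_\lambda (a, \ldots, a) Q_\lambda (a, \ldots, a)$ in $N$ variables. The choice $v = (\kappa_1^{-1/2}, 0, 0, \ldots)$ gives the \emph{Plancherel specialization}, denoted by $\mathrm{Pl}(N)$. For a finite set $T \subset \Z$, the \emph{correlation function} $\rho_{N, v}(T)$ is the probability that $T \subseteq \mathcal{X}(\lambda)$.

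Typical partitions have size of order $N^2$, and we study $\mathcal{X}(\lambda)$ near a point $uN$. The answer involves an equation on the circle $\mathbb{T} = \mathbb{R} / 2 \pi \Z$. Integrals over $\mathbb{T}$ are taken with respect to $d\theta / 2\pi$. We write $\widehat{f}_n = \int f e^{-in\theta}$ and $f_\pm = \max (\pm f, 0)$. Let $\mathcal{P}_r$ be convolution with the Poisson kernel, which multiplies $\widehat{f}_n$ by $r^{|n|}$. By Lemma \ref{sea} below, for each $u \in \mathbb{R}$ there is a unique real function $\e = \e_{v, u}$ such that
\begin{equation}
\label{dressed}
\e = \mathcal{P}_t \e_+ - \mathcal{P}_q \e_- + 2 \operatorname{Re} \sum_{n \ge 1} (1 - t^n) v_n e^{in\theta}, \qquad \int \e = -u,
\end{equation}
and this function is smooth. We call $\Sigma (v, u) = \{ \e > 0 \}$ the \emph{Fermi sea}. We call $(v, u)$ \emph{regular} if all zeros of $\e$ are simple. For each $v$, this holds for an open set of $u$ of full measure. We say that $(v^N, x_N)$, with $x_N \in \Z$, is an \emph{admissible sequence} if $\sup_n n^k |v_n^N - v_n| \to 0$ for every $k$ and $x_N / N \to u$ as $N \to \infty$, where $(v, u)$ is regular.

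\begin{thm}
\label{measure}
For each set $\Sigma$ that is the Fermi sea of a regular pair, there is a translation invariant point process on $\Z$, whose correlation functions $\rho_\Sigma$ depend only on $q$, $t$, and $\Sigma$, with the following property. For every admissible sequence with $\Sigma(v, u) = \Sigma$ and every finite $T \subset \Z$,
\[
\lim_{N \to \infty} \rho_{N, v^N} (x_N + T) = \rho_\Sigma (T).
\]
The density of this process is $\int_\Sigma \pi_\Sigma$, where $\pi_\Sigma$ is the unique solution of
\begin{equation}
\label{lieb}
\pi_\Sigma = \mathcal{P}_t (\textbf{1}_\Sigma \pi_\Sigma) + \mathcal{P}_q (\textbf{1}_{\mathbb{T} \setminus \Sigma} \pi_\Sigma), \qquad \int \pi_\Sigma = 1.
\end{equation}
\end{thm}

When $q = t$, the limit is the determinantal process with kernel $\int_\Sigma e^{-i(x - y)\theta}$, which is the discrete sine process if $\Sigma$ is an arc. In general, the limit is characterized by a linear evolution equation in $(q, t)$ started from this determinantal process (see Theorem \ref{smoothed} and Remark \ref{firstorder}).

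Conditioning the Macdonald measure with Plancherel specialization on $|\lambda| = n$ gives the \emph{$(q,t)$-Plancherel measure} on partitions of $n$. Let $\rho_n$ denote its correlation functions. The case $q = t$ of the next theorem is due to Borodin, Okounkov, and Olshanski \cite{BOO}.

\begin{thm}
\label{plancherel}
Let $v = (\kappa_1^{-1/2}, 0, \ldots)$ and $-2 \kappa_1^{-1/2} < u < 2 \kappa_1^{1/2}$. Then $(v, u)$ is regular, and $\Sigma = \Sigma (v, u)$ is an arc $(-\phi, \phi)$ with $0 < \phi < \pi$. If $x_n / \sqrt{n} \to u$, then $\rho_n (x_n + T) \to \rho_\Sigma (T)$ for every finite $T \subset \Z$.
\end{thm}

The \emph{Macdonald process} with specializations $X^{(i)}$ and $Y^{(i)}$, $1 \le i \le m$, gives a sequence of partitions $\lambda^{(1)} \supseteq \mu^{(1)} \subseteq \lambda^{(2)} \supseteq \cdots \subseteq \lambda^{(m)}$ probability proportional to
\[
P_{\lambda^{(1)}} \big( X^{(1)} \big) \prod_{i = 1}^{m - 1} \Big( Q_{\lambda^{(i)} / \mu^{(i)}} \big( Y^{(i)} \big) P_{\lambda^{(i + 1)} / \mu^{(i)}} \big( X^{(i + 1)} \big) \Big) Q_{\lambda^{(m)}} \big( Y^{(m)} \big).
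\]

\begin{thm}
\label{process}
Let $X^{(i)} = \mathrm{Pl}(a_i)$ and $Y^{(i)} = \mathrm{Pl}(b_i)$, where $a_1 = b_m = N$ and the other $a_i, b_i \ge 0$ are fixed. Suppose that $x_N / N \to u$, with $u$ and $\Sigma$ as in Theorem \ref{plancherel}. For any finite sets $T_1, \ldots, T_m \subset \Z$, the probability that $x_N + T_i \subseteq \mathcal{X}(\lambda^{(i)})$ for all $i$ converges as $N \to \infty$. The limit depends on the sequence $x_N$ only through $\Sigma$.
\end{thm}

\begin{rem}
Our proof uses Hilbert space positivity, and so it does not cover Macdonald measures with two unrelated specializations. We also do not obtain a closed formula for $\rho_\Sigma (T)$ when $|T| \ge 2$.
\end{rem}

For $q = t$, such results follow from the determinantal formulas of Okounkov \cite{Ok} and Okounkov and Reshetikhin \cite{OR}. Aggarwal \cite{Agg} rederived those formulas from Macdonald difference operators, and he raised the problem of reaching the correlation functions of the Macdonald process in a way that permits asymptotic analysis. He also identified the obstacle. Schur functions are eigenfunctions of a continuous family of difference operators, whereas for $q \ne t$ the parameters are fixed, and the observables of \cite{BC, BCGS} are too few.

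At fixed $q \ne t$, those observables have been used at the edge of the partition, for example by Dimitrov \cite{Dim} and Borodin \cite{Bor}. Global results are known when $q, t \to 1$ \cite{Ahn}. Gorin \cite{Gor} recently proved a law of large numbers at fixed $(q, t)$ for rows and columns of length proportional to $|\lambda|$. Van Peski \cite{VP} found local limits of a different kind for Hall-Littlewood processes with geometric specializations. For $q = 0$ the model is related to the $q$-boson chain \cite{Tsi}, whose correlation functions were studied in the physics literature by Bethe ansatz \cite{BIK}. To our knowledge, Theorems \ref{measure}--\ref{process} were not known for any pair $q \ne t$ in $[0, 1)$.

Our method is as follows. As Moll did for Jack measures \cite{Moll}, we view the measure as a coherent state of the Heisenberg algebra generated by the power sums. We show that the power sums act on particle configurations as sums of local operators with exponential tails. We then deform the parameters along the segment $(sq, st)$, $0 \le s \le 1$, which starts at the Schur case. The Macdonald basis rotates with a generator that is bilinear in these local operators, but has infinite range. In a state invariant under the Heisenberg algebra, the long range part of this generator can be integrated by parts. This leaves a closed linear equation for local expectations, which has a unique solution. To apply it, we first mix the coherent state with its low excitations, which makes it almost invariant. We then show that the mixing did not change the local limit.

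Several ideas come from physics. Bilinear generators of this form define the ``bilocal'' or $T\overline{T}$-type deformations of integrable spin chains, which are treated order by order in \cite{BBL, PJT}. Equations (\ref{dressed}) and (\ref{lieb}) have the form of the equations for the dressed energy and the root density in the Bethe ansatz \cite{YY}. Lemma \ref{most} is a Mermin-Wagner argument in the spirit of \cite{PS}.

Section 2 establishes locality, computes the generator, and proves uniqueness for the evolution equation. Section 3 proves Theorem \ref{measure}, and Section 4 proves Theorems \ref{plancherel} and \ref{process}. Throughout, $c$ and $C$ denote positive constants that may change from line to line.

\section{A Flow in the Macdonald Parameters}

\subsection{Macdonald Polynomials and Scalar Products}

We recall some facts from Chapter VI, Sections 2, 4, and 6 of \cite{Mac}. The function $P_\lambda$ is the monomial function $m_\lambda$ plus lexicographically smaller terms. The functions $| \lambda \rangle = b_\lambda^{1/2} P_\lambda$ are orthonormal for the scalar product in which $\| 1 \| = 1$ and the adjoint of $p_n$ is $n \kappa_n^{-1} \partial / \partial p_n$. Here $Q_\lambda = b_\lambda P_\lambda$ and
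\[
b_\lambda = \prod_{\square \in \lambda} b_\lambda (\square), \qquad b_\lambda (\square) = \frac{1 - t \cdot q^a t^l}{1 - q \cdot q^a t^l},
\]
where $a$ and $l$ are the arm and leg of $\square$. We put $b_\lambda (\square) = 1$ for $\square \notin \lambda$. A box of $\lambda$ corresponds to a hole of $\mathcal{X}(\lambda)$ together with a particle to its right, and then $a$ and $l$ count the holes and particles strictly between the two. Adding a box moves one particle one step to the right.

Consider the series
\[
E(z) = \exp \Big( - \sum_{n \ge 1} \frac{p_n (-z)^n}{n} \Big), \qquad G(z) = \exp \Big( \sum_{n \ge 1} \frac{\kappa_n p_n z^n}{n} \Big).
\]
By the Pieri rules, the $(\lambda, \mu)$ entry of multiplication by $E(z)$ (respectively $G(z)$) vanishes unless $\lambda / \mu$ is a vertical (respectively horizontal) strip. In that case it equals
\begin{equation}
\label{pieri}
z^{|\lambda| - |\mu|} \prod_{\square \in \lambda} \big( b_\lambda (\square) / b_\mu (\square) \big)^{\pm 1/2}.
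\end{equation}
For $E$, the sign is negative exactly when the row of $\square$ meets the strip. For $G$, it is positive exactly when the column of $\square$ meets the strip.

For $n \ge 1$, let $\alpha_{-n}$ be the matrix of multiplication by $\kappa_n^{1/2} p_n$ in the basis $| \lambda \rangle$, and let $\alpha_n$ be its adjoint. Let $D | \lambda \rangle = |\lambda| \, | \lambda \rangle$. Then
\begin{equation}
\label{heisenberg}
[\alpha_n, \alpha_m] = n \textbf{1}_{n + m = 0}, \qquad D = \sum_{n \ge 1} \alpha_{-n} \alpha_n.
\end{equation}
We let these matrices act in the same way on the configurations $\mathcal{X}(\lambda) + k$, for each \emph{charge} $k \in \Z$, and we let $\alpha_0$ be multiplication by $k$. They then commute with translations.

From now on we replace $(q, t)$ by $(sq, st)$, with $s \in [0, 1]$. Thus $\kappa_n$ and $\alpha_n$ depend on $s$, and a dot denotes $\partial_s$. Set
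\[
\beta_n = \frac{\dot{\kappa}_n}{2 \kappa_n}, \qquad \gamma_n = \frac{\beta_n}{n} \quad (n \ne 0), \qquad \gamma_0 = 0.
\]
Then $\gamma_{-n} = -\gamma_n$. We fix $\delta > 0$ such that $|\beta_n| \le C e^{-2 \delta |n|}$ for all $s$.

\subsection{Locality of the Power Sums}

For a finite interval $I \subset \Z$, let $\A_I$ be the algebra of operators that act only on the sites of $I$ and preserve the number of particles. Put $\A_\ell = \A_{[-\ell, \ell)}$. Let $\A$ be the algebra of bounded operators $X$ for which $\dist (X, \A_\ell)$ decays exponentially in $\ell$, and let $\tau_x X$ be the translate of $X$ by $x$.

Consider a family $X_{n_1, \ldots, n_k}$, continuous in $s$, and put $\mathfrak{n} = 2 + \sum |n_i|$. We call it \emph{tempered} if, uniformly in $s$,
\[
\| X_{n_1, \ldots, n_k} \| \le \mathfrak{n}^C, \qquad \dist (X_{n_1, \ldots, n_k}, \A_\ell) \le e^{C \mathfrak{n} - c \ell}.
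\]
Two tempered families satisfy
\begin{equation}
\label{commutator}
\| [X, \tau_x X'] \| \le \min \big( \mathfrak{n}^C, e^{C \mathfrak{n} - c|x|} \big).
\end{equation}
It follows that a sum of products of translates of tempered families is tempered, if each summand obeys the bound (\ref{commutator}) with $|x|$ the largest distance of a factor from the origin. Summing one index against exponentially decaying coefficients also preserves temperedness. We use these facts without comment, and we write $\equiv$ for equality up to a tempered family.

For a matrix $Y$ and a possibly infinite interval $I$, define $Y^I$ by freezing the outside of $I$. That is, the entry of $Y^I$ between two configurations is zero unless they agree outside $I$. If they agree, it is the entry of $Y$ obtained after filling all sites left of $I$ and emptying all sites right of $I$. The map $Y \mapsto Y^I$ does not increase norms.

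\begin{prop}
\label{local}
There is a family $J_n$, $n \ne 0$, with $J_n^* = J_{-n}$ and $\alpha_n^{[x, \infty)} = \sum_{y \ge x} \tau_y J_n$, such that both $J_n$ and $\dot{J}_n$ are tempered.
\end{prop}

\begin{proof}
For $I = [a, b]$, let
\[
\alpha_{n, I} = \alpha_n^{[a, b]} - \alpha_n^{[a + 1, b]} - \alpha_n^{[a, b - 1]} + \alpha_n^{[a + 1, b - 1]} \in \A_I, \qquad J_n = \sum_{b > 0} \alpha_{n, [0, b]}.
\]
The stated identity follows by telescoping, so it suffices to prove
\begin{equation}
\label{pieces}
\| \alpha_{n, I} \| + \| \dot{\alpha}_{n, I} \| \le \min \big( C (|n| + |I|)^3, e^{C|n| - c|I|} \big).
\end{equation}
We treat $\alpha_{-n}$ with $n \ge 1$. Fix $\varrho > 1$ with $\varrho \max (q, t) < 1$, and allow complex $s$ with $|s| \le \varrho$.

First we bound $\alpha_{-n}^I$ on this disc. We have $|\log b_\lambda (\square)| \le C e^{-c(a + l)}$, and the hook lengths in one row or column are distinct. Hence (\ref{pieri}) is at most $(C|z|)^r$ in absolute value for a strip of size $r$. At most $\binom{|I|}{r}$ such strips can be added or removed inside $I$, since their boxes have distinct contents. Thus $E(z)^I$ and $G(z)^I$ have norm at most $e^{C |z| |I|}$. Freezing is multiplicative on operators that only add boxes. Comparing logarithms gives
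\[
E(-z)^{-1} = \prod_{j \ge 0} G \big( (st)^j z \big) \prod_{j \ge 1} E \big( - (sq)^j z \big),
\]
so the inverse of $E(-z)^I$ obeys a bound of the same form. Since $\sum_n p_n z^{n - 1} = E'(-z) / E(-z)$, Cauchy's estimate yields
\begin{equation}
\label{disc}
\| \alpha_{-n, I} \| \le C \varsigma^{-n} e^{C \varsigma |I|} \qquad \text{for all $\varsigma \in (0, 1)$ and $|s| \le \varrho$}.
\end{equation}

Next we show that $\alpha_{-n, I}$ vanishes at $s = 0$ to order at least $|I| - 2n - 2$. Fix $\mu \subset \lambda$ differing by $n$ boxes inside $I$. These boxes involve at most $2n$ sites; call the other interior sites of $I$ \emph{idle}. The $(\lambda, \mu)$ entry of $p_n$ is a multiple of that of $\log E(1)$, where $E(1)$ is restricted to the partitions between $\mu$ and $\lambda$. The monomial $(sq)^a (st)^l$ in $b_\nu (\square)$ is a product over the sites strictly inside the hook. Replace the factor at each idle site $x$ by a free variable $z_x$. The $(\lambda, \mu)$ entry of $\alpha_{-n, I}$ becomes an analytic function of $s$ and the $z_x$ near zero.

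Set one $z_x$ equal to $0$. All hooks that pass over $x$ then drop out of (\ref{pieri}). So, for each of the four intervals defining $\alpha_{-n, I}$, the restricted matrix is a tensor product $E_- \otimes E_+$ of unipotent matrices acting to the left and right of $x$. Here $E_-$ does not depend on the right endpoint of the interval, and $E_+$ does not depend on the left endpoint. Its logarithm is $\log E_- \otimes 1 + 1 \otimes \log E_+$, and so the alternating sum over the four intervals is zero. The entry is therefore divisible by $\prod_x z_x$, which gives the claimed order of vanishing.

The Schwarz lemma and (\ref{disc}), with $\varsigma$ small, now give $\| \alpha_{-n, I} \| \le e^{Cn - c|I|}$ for $|s| \le \varrho^{1/2}$. This implies the exponential bound in (\ref{pieces}).

Finally, let $s \in [0, 1]$. Partitions frozen outside $I$ have size at most $|I|^2$, so (\ref{heisenberg}) gives $\| \alpha_{-n, I} \| \le 4 |I|$. By (\ref{disc}), a Taylor polynomial of degree $C(n + |I|)$ approximates $\alpha_{-n, I}$ and its derivative on $[0, 1]$ within $1$. Markov's inequality for polynomials gives the remaining bound.
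\end{proof}

Let $J_0$ be the indicator that the site $0$ is occupied. For $n, m \in \Z$, write
\[
J_n (x) = \tau_x J_n, \qquad A_n (x) = \sum_{y \ge x} J_n (y), \qquad B_n (x) = \alpha_n - A_n (x), \qquad j_{n, m} = [\alpha_n, A_m].
\]
Here and below, $A_n = A_n (0)$, $B_n = B_n (0)$, and $S_n = A_n - B_n$. Evaluation on the empty configuration and on the full configuration are characters of $\A$. We call $X \in \A$ \emph{neutral} if both vanish on $X$. In that case $\sum_x \tau_x X$ converges absolutely on each basis vector. Commutators are neutral, and so is $J_n$ for $n \ne 0$.

\begin{lem}
\label{half}
Let $X$ be a neutral tempered family such that $\sum_{x \in \Z} \tau_x X$ is a scalar. Then $Y = \sum_{x \ge 0} \tau_x X$ is tempered. In particular, $j_{n, m}$ is tempered.
\end{lem}

\begin{proof}
Since $Y$ is a scalar minus $\sum_{x < 0} \tau_x X$, freezing the sites $\ge \ell$ changes it by at most $2 \sum_{d \ge \ell} \dist (X, \A_d)$ in norm. By the original expression for $Y$, the same holds for freezing the sites $< -\ell$. Hence $\| Y - Y^{[-\ell, \ell)} \| \le 4 \sum_{d \ge \ell} \dist (X, \A_d)$. For $\ell = 0$ the frozen operator is the diagonal entry of $Y$ at $\Z_{< 0}$. By neutrality, this is at most $2 \sum_{d \ge 0} \dist (X, \A_d)$ in absolute value. For the last claim, take $X = [\alpha_n, J_m]$ and use (\ref{heisenberg}).
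\end{proof}

We also record the identities
\begin{equation}
\label{twohalves}
[A_n (y), A_m] = - \tau_y j_{m, n} - [A_n (y), B_m] = j_{n, m} - [B_n (y), A_m].
\end{equation}
The commutator in the middle expression decays as in (\ref{commutator}) for $y \ge 0$, and the one on the right does so for $y \le 0$. In particular, $[A_n, A_m]$ is tempered, and $\| [A_n (y), A_m] \| \le \mathfrak{n}^C$ for all $y$.

\subsection{The Generator}

\begin{prop}
\label{generator}
There is a real antisymmetric matrix $\G$, commuting with $D$ and bounded by a polynomial in $D$, such that $\dot{\alpha}_n = [\G, \alpha_n]$ for all $n$. For some neutral tempered $R$, it is given by
\begin{equation}
\label{bilocal}
\G = \sum_{n \in \Z} \gamma_n \sum_{x \ge y} J_{-n} (x) J_n (y) + \sum_{y} \tau_y R.
\end{equation}
\end{prop}

\begin{proof}
The substitution $p_n \mapsto \kappa_n^{-1/2} p_n$ sends the $| \lambda \rangle$ to a basis $f_\lambda (s)$ that is orthonormal for the scalar product at $s = 0$. In this basis, $\alpha_{-n}$ is the matrix of the fixed operator $p_n$. Hence $\dot{\alpha}_n = [\G, \alpha_n]$, where $\G (\lambda, \mu) = - \langle f_\lambda, \dot{f}_\mu \rangle$ is antisymmetric. Differentiate the substitution and use the triangularity of $P_\mu$. This shows that $\dot{f}_\mu + \sum_{n \ge 1} \gamma_n \alpha_{-n} \alpha_n f_\mu$ is a combination of those $f_\nu$ with $\nu$ lexicographically at most $\mu$. Therefore
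\[
\G = \sum_{n \ge 1} \gamma_n \Sgn (\alpha_{-n} \alpha_n).
\]
Here $\Sgn$ removes the diagonal. It multiplies the $(\lambda, \mu)$ entry by $1$ if the rightmost site at which the two configurations differ is occupied in $\lambda$, and by $-1$ otherwise.

On $\A_I$, the map $\Sgn$ has norm at most $2|I|$. Indeed, the part of a matrix whose rightmost change is a prescribed one at $x$ is obtained by taking its block diagonal with respect to the sites right of $x$, and multiplying on both sides by projections. This gives the polynomial bound.

Now expand $\alpha_{-n} \alpha_n = \sum_{I, I'} \alpha_{-n, I} \alpha_{n, I'}$. On a term with $I \cap I' = \varnothing$, the map $\Sgn$ acts by $1$ if $I$ is to the right of $I'$, and by $-1$ otherwise. Since $\gamma_n$ is odd, these terms agree with the corresponding terms of the first sum in (\ref{bilocal}). By (\ref{pieces}), the terms with intersecting intervals, in both expressions, can be collected into $\sum_y \tau_y R$.
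\end{proof}

The next lemma says that the flow changes a half-line sum only by a rescaling and by a flux through the origin.

\begin{lem}
\label{flux}
We have $\dot{A}_m - [\G, A_m] \equiv \beta_m A_m + \sum_n \gamma_n j_{-n, m} S_n$.
\end{lem}

\begin{proof}
For $Y = A_m$ or $Y = \alpha_m$, the formula (\ref{bilocal}) gives, entrywise,
\[
[\G, Y] = \sum_y \bigg( \sum_n \gamma_n \Big( [A_{-n} (y), Y] J_n (y) + J_{-n} (y) [B_n (y + 1), Y] \Big) + [\tau_y R, Y] \bigg).
\]
Define the neutral tempered family $\Theta_m = \sum_n \gamma_n \big( J_{-n} \, \tau_1 j_{m, n} - j_{m, -n} J_n \big) + [R, \alpha_m]$. Taking $Y = \alpha_m$ and using (\ref{heisenberg}), we find $\dot{\alpha}_m = \beta_m \alpha_m + \sum_y \tau_y \Theta_m$. So Lemma \ref{half} applies to $\Theta_m + \beta_m J_m - \dot{J}_m$, and it gives
\[
\sum_{y \ge 0} \tau_y \Theta_m \equiv \dot{A}_m - \beta_m A_m.
\]
Now take $Y = A_m$. Use the first form of (\ref{twohalves}) for $y \ge 0$ and the second for $y < 0$. We find
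\[
[\G, A_m] \equiv \sum_{y \ge 0} \tau_y \Theta_m + \sum_n \gamma_n \big( j_{-n, m} B_n + A_{-n} j_{n, m} \big).
\]
Since $A_{-n} j_{n, m} \equiv j_{n, m} A_{-n}$ and $\gamma_n$ is odd, the last sum is $\equiv - \sum_n \gamma_n j_{-n, m} S_n$.
\end{proof}

\subsection{An Evolution Equation}

We call a bounded linear functional $\nu$ on $\A$ \emph{stationary} (at a given $s$) if $\nu ([\alpha_n, X]) = 0$ for all $n$ and all $X \in \A$. For $X \in \bigcup_\ell \A_\ell$, define
\begin{equation}
\label{ell}
\mathcal{L}_s X = - [\G, X] - \sum_n \gamma_n [\alpha_{-n}, S_n X].
\end{equation}
Each of the two terms is unbounded in general, but their unbounded parts cancel.

\begin{prop}
\label{unique}
The operator $\mathcal{L}_s X$ lies in $\A$ and is norm continuous in $s$. Let $(\nu_s)_{0 \le s \le 1}$ be a bounded, weakly continuous family of linear functionals on $\A$. Suppose that $\nu_s$ is stationary at $s$, and that $\dot{\nu}_s (X) = \nu_s (\mathcal{L}_s X)$ for all $X \in \bigcup_\ell \A_\ell$. If $\nu_0 = 0$, then $\nu_s = 0$ for all $s$.
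\end{prop}

\begin{proof}
Let $\ell \ge 1$, let $I = [-\ell, \ell)$, and let $X \in \A_\ell$ with $\| X \| \le 1$. Write $O_\ell$ for any operator $Y$ with $\| Y \| \le C \ell$ and $\dist (Y, \A_{\ell + d}) \le C \ell e^{-cd}$ for all $d \ge 0$.

Let $\G'$ be the part of (\ref{bilocal}) in which $x$ and $y$ lie in $I$. We have $\dist (\G', \A_{\ell + d}) \le C \ell e^{-cd}$, because the contribution of a pair $(x, y)$ decays exponentially in the distance from $\{ x, y \}$ to the complement of $[-\ell - d, \ell + d)$. Moreover, $\G' + \G'^*$ is a sum of commutators $\gamma_n [J_{-n} (x), J_n (y)]$ and translates of $R + R^*$, so it has norm at most $C \ell$. Hence $\G' = \G_\ell + O_\ell$, where $\G_\ell \in \A_\ell$ is the anti-Hermitian part of $(\G')^I$.

Expand $[\G - \G', X]$ by the Leibniz rule. For $x \in I$, the commutator $[J_{-n} (x), X]$ is multiplied by $B_n (-\ell)$. For $x$ at distance $d$ from $I$, it is exponentially small in $d$, and its multiplier differs from $B_n (-\ell)$ by at most $2 \ell + d$ translates of $J_n$. The commutators $[J_n (y), X]$ are treated symmetrically. Thus
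\begin{align*}
[\G - \G', X] &= \sum_n \gamma_n \big( [\alpha_{-n}, X] B_n (-\ell) + A_{-n} (\ell) [\alpha_n, X] \big) + O_\ell \\
&= - \sum_n \gamma_n S_n' [\alpha_{-n}, X] + O_\ell,
\end{align*}
where $S_n' = A_n (\ell) - B_n (-\ell)$. By Lemma \ref{half}, $\sum_n \gamma_n [\alpha_{-n}, S_n'] X = O_\ell$. We conclude that
\[
\mathcal{L}_s X = - [\G_\ell, X] - \sum_n \gamma_n [\alpha_{-n}, (S_n - S_n') X] + O_\ell.
\]
Since $S_n - S_n'$ is a finite sum of translates of $\pm J_n$, this proves the first claim. Moreover, stationary functionals vanish on the middle term.

Let $\eta_\ell (s)$ be the norm of $\nu_s$ on $\A_\ell$, and suppose that $\nu_{s_0} = 0$. The term $[\G_\ell, X]$ generates isometries of $\A_\ell$, so Duhamel's formula gives
\[
\eta_\ell (s) \le C \ell \int_{s_0}^s \sum_{d \ge 0} e^{-cd} \eta_{\ell + d} (s') \, ds'.
\]
Fix $L$, and put $\eta (s) = \max_{\ell \le L} e^{c(L - \ell)/2} \eta_\ell (s)$. Since all $\eta_\ell$ are uniformly bounded, we obtain $\eta (s) \le C' L \int_{s_0}^s (\eta + 1)$. Therefore $\eta_\ell (s) \le \exp \big( C' L (s - s_0) - c (L - \ell) / 2 \big)$. Letting $L \to \infty$ shows that $\nu_s = 0$ for $0 \le s - s_0 < c / (2C')$. Finitely many such steps cover $[0, 1]$.
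\end{proof}

\section{Correlation Functions of the Macdonald Measure}

\subsection{The Fermi Sea}

\begin{lem}
\label{sea}
Equation (\ref{dressed}) has a unique solution in $L^1$. It is smooth, and depends continuously on $(v, u)$ in $C^\infty$. For each $v$, the set of $u$ such that $(v, u)$ is regular is open and has full measure. On this set, $- \partial_u \int \e_+ = \int_\Sigma \pi_\Sigma$.
\end{lem}

\begin{proof}
Choose $c_0 \in (0, 1)$ so that both Poisson kernels lie between $c_0$ and $c_0^{-1}$. Given real functions $\e$ and $\e'$, put $\Delta = \e - \e'$, $\Delta_1 = \e_+ - \e_+'$, and $\Delta_2 = \e_-' - \e_-$. Then $\Delta = \Delta_1 + \Delta_2$ and $|\Delta| = |\Delta_1| + |\Delta_2|$. Subtracting $c_0$ from both kernels gives
\begin{equation}
\label{doeblin}
\| \mathcal{P}_t \Delta_1 + \mathcal{P}_q \Delta_2 \|_1 \le (1 - c_0) \| \Delta \|_1 + c_0 \Big| \int \Delta \Big|.
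\end{equation}
So the right side of (\ref{dressed}) is a contraction on functions of mean $-u$. This gives existence, uniqueness, and continuity in $L^1$, which the equation improves to $C^\infty$. The same argument applies to (\ref{lieb}).

Let $\Delta = \e_{v, u} - \e_{v, u'}$ with $u < u'$. Then (\ref{doeblin}) gives $\| \Delta \|_1 \le \int \Delta$. Hence $\Delta \ge 0$, and the equation gives $c_0 \le \Delta / (u' - u) \le c_0^{-1}$. The set $\{ \e_{v, u} (\theta) = 0 \}$ is therefore the graph of a Lipschitz function $u = U(\theta)$, and $U'(\theta) = 0$ at a multiple zero. The values of $U$ at such points form a null set. Openness follows from continuity. Finally, the quotients $\Delta / (u' - u)$ are bounded in $C^1$, and at a regular point each of their limits solves (\ref{lieb}).
\end{proof}

Fix an admissible sequence, and let $\e = \e_{v^N, x_N / N}$, computed with the original parameters $(q, t)$. We translate configurations by $-x_N$, so that the charge is $-x_N = N \int \e$ and the point of observation is the origin. For $s \in [0, 1]$, define
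\[
\mathsf{a}_n = N \kappa_n^{1/2} \widehat{(\e_+)}_n, \qquad \mathsf{b}_n = - N \kappa_n^{-1/2} \widehat{(\e_-)}_n, \qquad \zeta_n = \mathsf{a}_n + \mathsf{b}_n.
\]
Only $\kappa_n$ depends on $s$ here, so $\dot{\mathsf{a}}_n = \beta_n \mathsf{a}_n$ and $\dot{\zeta}_n = \beta_n (\mathsf{a}_n - \mathsf{b}_n)$. The sequence $\zeta_n / N$ decays rapidly, uniformly in $s$ and $N$. Set
\[
W = \exp \Big( \sum_{n \ne 0} \frac{\zeta_n \alpha_{-n}}{n} \Big), \qquad \Psi = W | \varnothing \rangle, \qquad \tilde{\alpha}_n = \alpha_n - \zeta_n, \qquad H = W D W^* = \sum_{n \ge 1} \tilde{\alpha}_{-n} \tilde{\alpha}_n.
\]
Also set $\tilde{A}_n = A_n - \mathsf{a}_n$ and $Z_n = 2 \tilde{A}_n - \tilde{\alpha}_n = S_n - (\mathsf{a}_n - \mathsf{b}_n)$.

At $s = 1$, the $n$th Fourier coefficient of (\ref{dressed}) says that $\zeta_n = N \kappa_n^{1/2} v_n^N$ for $n \ge 1$. By the Cauchy identity, $\Psi$ is then proportional to $\sum_\lambda P_\lambda (X) Q_\lambda$, and so $|\Psi (\lambda)|^2 = \textbf{MM}_{N, v^N} (\lambda)$. At $s = 0$ we obtain a Schur measure with $\zeta_n = N \widehat{\e}_n$. This path was chosen so that $Z_n$, which drives the flux in Lemma \ref{flux}, remains small.

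The constants below depend on $\e$ only through bounds on its derivatives and a lower bound on $|\e| + |\e'|$. In particular, they are uniform near a regular pair.

\subsection{The Schur Case}

\begin{lem}
\label{schur}
Let $s = 0$, and let $Y_n, Y_n' \in \{ \tilde{\alpha}_n, \tilde{A}_n \}$.
\begin{enumerate}
\item For every vector $\xi$ in the domain of $H^2$, we have
\[
\| Y_n \xi \| \le \mathfrak{n}^C \sqrt{\log N} \, \| (H + 1) \xi \|, \qquad \| Y_m Y_n' \xi \| \le \mathfrak{n}^C \log N \, \| (H + 1)^2 \xi \|.
\]
\item There is a state $\omega_\Sigma^0$ on $\A$, depending only on $\Sigma$, with the following property. If $E = o(N)$ and $X \in \A$, then $\| \textbf{1}_{H \le E} (X - \omega_\Sigma^0 (X)) \textbf{1}_{H \le E} \| \to 0$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the fermionic Fock space \cite{Ok} over $\ell^2 (\Z) = L^2 (\mathbb{T})$, with basis $e_x = e^{ix\theta}$. Let $\Pi$ be the projection onto $x \ge 0$. Up to additive constants, $\alpha_n$ and $A_n$ are the second quantizations of $e^{-in\theta}$ and $\Pi e^{-in\theta} \Pi$. Let $\varphi (\theta) = \exp ( iN \int_0^\theta \e (\theta') \, d\theta' )$, which is a function on $\mathbb{T}$. Up to a phase, $W | \lambda \rangle$ is the wedge product of the $\varphi e_j$ with $j \in \mathcal{X}(\lambda)$. Thus $\Psi$ corresponds to the projection $K = \varphi (1 - \Pi) \overline{\varphi}$, which has entries
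\begin{equation}
\label{kernel}
K(x, x - n) = \sum_{k > x} \widehat{\varphi}_k \overline{\widehat{\varphi}_{k - n}}.
\end{equation}
Since the zeros of $\e$ are simple, van der Corput's lemma gives
\begin{equation}
\label{corput}
|\widehat{\varphi}_k|^2 \le C / N \qquad \text{for $|k| \le cN$}.
\end{equation}
Let $\e^h (\theta)$ be the average of $\e$ over $[\theta - h/2, \theta + h/2]$. By Parseval's identity,
\begin{equation}
\label{wigner}
\sum_k \widehat{\varphi}_k \overline{\widehat{\varphi}_{k - n}} \, e^{i (k - n/2) h} = \int e^{-in\theta} e^{iNh \e^h}.
\end{equation}

We first show that $\langle \Psi, \tilde{A}_n \Psi \rangle = O(\mathfrak{n})$. Summing (\ref{kernel}) over $x \ge n_+$ gives
\[
\langle \Psi, A_n \Psi \rangle = \sum_k (k - n/2)_+ \, \widehat{\varphi}_k \overline{\widehat{\varphi}_{k - n}} + O(\mathfrak{n}).
\]
Write $2 k_+ = k + \pi^{-1} \int_{\mathbb{R}} (1 - \cos kh) h^{-2} dh$ and apply (\ref{wigner}). Replacing $\e^h$ by $\e$ in the result gives exactly $\mathsf{a}_n$. So it suffices to show, for a small constant $h_0$, that
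\[
\int_{|h| \le h_0} \frac{dh}{h^2} \int e^{-in\theta} \big( \cos (Nh\e) - \cos (Nh\e^h) \big) = O(\mathfrak{n}).
\]
Use a smooth partition of unity in $\theta$. Near a zero of $\e$, take $\e$ and $\e^h$ as the variables of integration in the two terms. The resulting densities differ by $O(\mathfrak{n} h^2)$ in $L^1$. Away from the zeros, fix $\theta$ and substitute $h' = h \e^h / \e$ in $\int (1 - \cos (Nh\e^h)) h^{-2} dh$. Then $h^{-2} dh = (h'^{-2} + O(1)) \, dh'$. Both contributions are $O(\mathfrak{n})$.

Next we bound the Hilbert-Schmidt norm of $[K, \Pi]$. The projection $K$ commutes with $-i \partial_\theta - N \e$. Hence $(x - y) K(x, y) = N \sum_n \widehat{\e}_n [e^{in\theta}, K] (x, y)$. The $n$th commutator is a sum of $|n|$ terms $\pm \widehat{\varphi}_{x - j} \overline{\widehat{\varphi}_{y - j'}}$ with $|j|, |j'| \le |n|$. For $|n| \le cN / 2$, the bound (\ref{corput}) and $\sum |\widehat{\varphi}_k|^2 = 1$ give
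\[
\sum_{x \ge 0 > y} \frac{|\widehat{\varphi}_{x - j}|^2 |\widehat{\varphi}_{y - j'}|^2}{(x - y)^2} \le \frac{C \log N}{N^2}.
\]
Larger $n$ are negligible, since $\e$ is smooth. Thus $\| [K, \Pi] \|_{\mathrm{HS}}^2 \le C \log N$.

Let $\mathcal{N} \le 2H$ be the number of particles and holes relative to $K$; it commutes with $H$. Let $Y$ be the second quantization of a bounded operator $O$, normally ordered with respect to $K$. Then $Y$ changes $\mathcal{N}$ by at most $2$, and it satisfies the standard bound (see \cite{CR})
\[
\| Y \xi \| \le C \big( \| O \| + \| [K, O] \|_{\mathrm{HS}} \big) \| (\mathcal{N} + 1) \xi \|.
\]
The first statement follows.

For the second, replace $h$ by $h / N$ in (\ref{wigner}). This shows that the complex measures $\sum_k \widehat{\varphi}_k \overline{\widehat{\varphi}_{k - n}} \delta_{k / N}$ converge weakly to the image of $e^{-in\theta} d\theta / 2\pi$ under $\e_{v, u}$. By (\ref{corput}), no mass accumulates at $0$. So (\ref{kernel}) gives $K(x, y) \to \int_\Sigma e^{-i(x - y)\theta}$. Let $\omega_\Sigma^0$ be the quasi-free state with this kernel.

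In the range of $\textbf{1}_{H \le E}$, the modes $\varphi e_j$ with $j < -E$ are filled and those with $j > E$ are empty. By (\ref{corput}), the projection of a fixed $e_x$ onto the remaining modes has norm $o(1)$. So any $X \in \A_\ell$ is within $o(1)$ of a polynomial in the fermion operators of the modes with $|j| > E$. The compression of such a polynomial by $\textbf{1}_{H \le E}$ is the scalar given by its expectation in $\Psi$. By Wick's theorem, this expectation tends to $\omega_\Sigma^0 (X)$.
\end{proof}

\subsection{A Modified Flow}

We now work in the space of Hilbert-Schmidt operators $\Xi$ on configurations of charge $-x_N$. The operators above act on it by left multiplication. Define $\nabla_n \Xi = [\alpha_n, \Xi]$. The $\nabla_n$ commute with each other, $\nabla_n^* = \nabla_{-n}$, and $[\nabla_n, Y] = [\alpha_n, Y]$ for a left multiplication $Y$. Let $\mathcal{D} = \sum_n \gamma_n (\mathsf{a}_n - \mathsf{b}_n) \alpha_{-n}$. This operator is anti-Hermitian, and $[\alpha_n, \mathcal{D}] = \dot{\zeta}_n$.

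For $\chi \in \{ 0, 1 \}$, consider the equation
\begin{equation}
\label{flow}
\dot{\Xi} = \mathcal{T} \Xi, \qquad \mathcal{T} \Xi = [\G + \mathcal{D}, \Xi] + \chi \sum_n \gamma_n Z_n \nabla_{-n} \Xi.
\end{equation}
We have $\partial_s \tilde{\alpha}_n = [\G + \mathcal{D}, \tilde{\alpha}_n]$. So for $\chi = 0$, the operator $r^H$ solves (\ref{flow}) for each $r \in [0, 1)$, where $0^H$ is the projection onto $\Psi$. The additional term for $\chi = 1$ will produce the second term of (\ref{ell}). It makes the flow non-unitary, but
\begin{equation}
\label{almostskew}
\mathcal{T} + \mathcal{T}^* = - \chi \sum_n \gamma_n [\alpha_{-n}, S_n]
\end{equation}
is bounded independently of $N$, by Lemma \ref{half}.

Let $\Lambda \Xi = \Xi + D \Xi + \Xi D$, and call $\Xi$ \emph{smooth} if $\| \Lambda^k \Xi \| < \infty$ for all $k$. For fixed $N$, any smooth datum at $s = 1$ extends to a smooth solution of (\ref{flow}) on $[0, 1]$. To see this, note that $[\G, \cdot]$ is skew and commutes with $\Lambda$. The rest of $\mathcal{T}$ is a sum of terms $\mathcal{T}_d$ that shift $\Lambda$ by $d$ and satisfy $\| \mathcal{T}_d \Lambda^{-1} \| \le C_N e^{-c|d|}$, because $\alpha_n$ and its frozen version $A_n$ are bounded by $C_N \mathfrak{n} (D + 1)^{1/2}$. With (\ref{almostskew}), this gives $| \operatorname{Re} \langle \Lambda^k \Xi, \Lambda^k \mathcal{T} \Xi \rangle | \le C_{k, N} \| \Lambda^k \Xi \|^2$. Hence the solutions of the finite-dimensional truncations $\Lambda \le L$ are bounded in all of these norms, and a subsequence converges to a smooth solution.

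Let $\mathcal{Y}$ consist of the operators $\tilde{\alpha}_n$, $\tilde{A}_n$, and $\nabla_n$, each with weight $w_Y = e^{-\delta |n|}$, and the identity, with weight $1$. Define
\[
M_0 = \sum_n e^{-\delta |n|} \| \nabla_n \Xi \|, \qquad M_1 = \sum_{Y \in \mathcal{Y}} w_Y \| Y \Xi \|, \qquad M_2 = \sum_{Y, Y' \in \mathcal{Y}} w_Y w_{Y'} \| Y Y' \Xi \|.
\]

\begin{lem}
\label{gronwall}
Let $\Xi$ be a smooth solution of (\ref{flow}). Each of $\| \Xi \|$, $M_0$, $M_1$, and $M_2$ varies over $s \in [0, 1]$ by at most a factor $C$, independent of $N$. Moreover, for all $s, s' \in [0, 1]$,
\begin{align*}
\| \tilde{A}_n \Xi \| (s) &\le \mathfrak{n}^C \big( \| \tilde{A}_n \Xi \| + M_1 \big) (s'), \\
\| H \Xi \| (s) &\le C \big( \| H \Xi \| + M_2 + N M_0 \big) (s').
\end{align*}
\end{lem}

\begin{proof}
Put $Y^\bullet = \dot{Y} - [\mathcal{T}, Y]$. This is a derivation, and by (\ref{almostskew}),
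\begin{equation}
\label{derivative}
\big| \partial_s \| Y \Xi \| \big| \le C \| Y \Xi \| + \| Y^\bullet \Xi \|.
\end{equation}
For $\chi = 0$ we have $\tilde{\alpha}_m^\bullet = \nabla_m^\bullet = 0$, and Lemma \ref{flux} gives
\[
\tilde{A}_m^\bullet \equiv \beta_m \tilde{A}_m + \sum_n \gamma_n j_{-n, m} Z_n.
\]
Here the terms of order $N$ have canceled by the choice of $\mathsf{a}_n$ and $\mathsf{b}_n$. For $\chi = 1$, we must add to $Y^\bullet$ the term
\begin{equation}
\label{extra}
\sum_n \gamma_n \big( [Y, Z_n] \nabla_{-n} - Z_n [\nabla_{-n}, Y] \big).
\end{equation}
The commutator of an element of $\mathcal{Y}$ with another one, or with a tempered family, is tempered. So in both cases, for $Y \in \mathcal{Y}$, we can write
\[
Y^\bullet = \sum_{Y' \in \mathcal{Y}} w_{Y'}^2 X_{Y, Y'} Y',
\]
where the family $X_{Y, Y'}$ is tempered and does not depend on $N$. If $Y = \nabla_m$, then only the $Y' = \nabla_n$ occur. Summing (\ref{derivative}) gives $|\dot{M}_0| \le C M_0$ and $|\dot{M}_1| \le C M_1$. For $M_2$, use the Leibniz rule and commute the tempered factors to the left; this gives $|\dot{M}_2| \le C M_2$. The bound for $\tilde{A}_n$ follows from (\ref{derivative}) and $\| \tilde{A}_n^\bullet \Xi \| \le \mathfrak{n}^C M_1$.

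Finally, $H^\bullet$ is $\chi$ times the expression (\ref{extra}) with $Y = H$. Up to a scalar, $H = D - \sum_{m \ne 0} \zeta_m \alpha_{-m}$. Hence $[\nabla_{-n}, H] = -n \tilde{\alpha}_{-n}$ and $\| [H, Z_n] + n Z_n \| \le \mathfrak{n}^C N$. Thus $\| H^\bullet \Xi \| \le C (M_2 + N M_0)$, and we apply (\ref{derivative}) once more.
\end{proof}

Apply Lemma \ref{gronwall} with $\chi = 0$ to $\Xi_r = r^H / \| r^H \|$, and use the first part of Lemma \ref{schur} at $s = 0$. We find that, at $s = 1$,
\begin{equation}
\label{rigid}
\| \tilde{A}_n \Psi \| \le \mathfrak{n}^C \sqrt{\log N}, \qquad M_2 (\Xi_r) + \| H \Xi_r \| \le C_r \log N.
\end{equation}
For $n = 0$, the first bound says that under the Macdonald measure,
\begin{equation}
\label{height}
\mathbb{E} \Big( \# \{ i : \lambda_i - i \ge x_N \} - N \int \e_+ \Big)^2 \le C \log N.
\end{equation}

We can now prove a weaker form of Theorem \ref{measure}. At $s = 1$, write $\langle X \rangle_r = \langle \Xi_r, X \Xi_r \rangle$ and $\langle X \rangle = \langle \Psi, X \Psi \rangle$.

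\begin{thm}
\label{smoothed}
There is a unique bounded, weakly continuous family $(\nu_s)$ of stationary functionals with $\dot{\nu}_s = \nu_s \circ \mathcal{L}_s$ and $\nu_0 = \omega_\Sigma^0$. These functionals are positive and nonzero. Put $\omega_\Sigma = \nu_1 / \nu_1 (1)$. Then for every admissible sequence with Fermi sea $\Sigma$ and every $X \in \A$,
\[
\lim_{r \to 1} \limsup_{N \to \infty} \big| \langle X \rangle_r - \omega_\Sigma (X) \big| = 0.
\]
\end{thm}

\begin{proof}
Uniqueness is Proposition \ref{unique}. Take any subsequence of $N$, and any $r = r_N \to 1$ such that $C_r \log N = o(N)$. Let $\Xi$ be a smooth solution of (\ref{flow}) with $\chi = 1$ that equals $\Xi_r$ at $s = 1$. The operator $r^H$ is a tensor product over the oscillators $\tilde{\alpha}_{\pm n}$, and summing a geometric series gives
\[
\| \nabla_n \Xi_r \|^2 = |n| \frac{1 - r^{|n|}}{1 + r^{|n|}}.
\]
By Lemma \ref{gronwall} and (\ref{rigid}), we therefore have, uniformly in $s$,
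\[
c \le \| \Xi \| \le C, \qquad M_0 = o(1), \qquad \| H \Xi \| = o(N).
\]

Put $\nu_s^N (X) = \langle \Xi, X \Xi \rangle$. For $X \in \A_\ell$, we compute
\[
X \mathcal{T} + \mathcal{T}^* X = - [\G + \mathcal{D}, X] + \sum_n \gamma_n \big( X Z_n \nabla_{-n} - \nabla_{-n} Z_n X \big) = \mathcal{L}_s X + \sum_n \gamma_n [X, S_n] \nabla_{-n}.
\]
In the last step, the constants in $Z_n$ cancel against $\mathcal{D}$. Hence $\dot{\nu}_s^N (X) = \nu_s^N (\mathcal{L}_s X) + O(M_0)$. By the Arzel\`a-Ascoli theorem, a further subsequence converges to a family of positive functionals $\nu_s'$ that solves the evolution equation. Each $\nu_s'$ is stationary, since
\[
\big| \nu_s^N ([\alpha_n, X]) \big| \le \| X \| \, \| \Xi \| \big( \| \nabla_n \Xi \| + \| \nabla_{-n} \Xi \| \big) \to 0.
\]

At $s = 0$, choose $E = o(N)$ with $\| H \Xi \| = o(E)$. Then $\| \Xi - \textbf{1}_{H \le E} \Xi \| \to 0$. So the second part of Lemma \ref{schur} gives $\nu_0' = \nu_0' (1) \omega_\Sigma^0$. Thus $\nu_s = \nu_s' / \nu_0' (1)$ has the required properties. Since $\nu_1' (1) = 1$, we get $\lim \langle X \rangle_{r_N} = \nu_1' (X) = \omega_\Sigma (X)$. As the subsequence and $r_N$ were arbitrary, the theorem follows.
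\end{proof}

\begin{rem}
\label{firstorder}
The evolution equation can be used for computations. Let $\Sigma = (-\phi, \phi)$, let $\eta_x = J_0 (x)$, and let $d_x = |\eta_x - \eta_{x + 1}|$. At $s = 0$, only $\gamma_{\pm 1} = \pm (q - t) / 2$ are nonzero, and (\ref{ell}) gives
\[
\mathcal{L}_0 1 = (q - t)(2 \eta_0 - 1), \qquad \mathcal{L}_0 \eta_0 = (q - t) \big( \eta_0 - \tfrac{1}{2} d_0 - \tfrac{1}{2} d_{-1} \big).
\]
So the density at parameters $(sq, st)$ has derivative $-2 (q - t) \sin^2 \phi / \pi^2$ at $s = 0$, in agreement with (\ref{lieb}). In the same way, the derivative of $\rho_\Sigma (\{ 0, 1 \})$ at $s = 0$ is
\[
(q - t) \Big( (1 - 2 \phi / \pi) \rho^0 (\{ 0, 1 \}) - \rho^0 (\{ 0, 2 \}) + 2 \rho^0 (\{ 0, 1, 2 \}) \Big),
\]
where $\rho^0$ denotes the correlation functions of the discrete sine process.
\end{rem}

\subsection{Proof of Theorem \ref{measure}}

From now on $s = 1$. It remains to pass from $r \to 1$ to $r = 0$. By a \emph{limit state} of an admissible sequence we mean a subsequential limit of $\langle \cdot \rangle$ on $\A$. Let $\Psi_\lambda$ be the normalization of $\tilde{\alpha}_{-\lambda_1} \tilde{\alpha}_{-\lambda_2} \cdots \Psi$, with one factor for each nonzero part of $\lambda$. These vectors form an orthonormal basis, and $H \Psi_\lambda = |\lambda| \Psi_\lambda$.

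\begin{lem}
\label{stationary}
A stationary limit state is equal to $\omega_\Sigma$.
\end{lem}

\begin{proof}
Let $\omega$ be the limit state. We have $\langle \tilde{\alpha}_{-n} \xi, X \xi' \rangle = \langle \xi, [\alpha_n, X] \xi' \rangle + \langle \xi, X \tilde{\alpha}_n \xi' \rangle$. By induction, this identity and its adjoint give $\langle \Psi_\lambda, X \Psi_\mu \rangle \to \textbf{1}_{\lambda = \mu} \omega (X)$ along the subsequence, for all $X \in \A$. Hence $\langle X \rangle_r \to \omega (X)$ for every $r < 1$, and Theorem \ref{smoothed} applies.
\end{proof}

We first prove stationarity at most sites. Fix $\sigma > 0$ so that $(v, u')$ is regular whenever $|u' - u| \le 3 \sigma$.

\begin{lem}
\label{most}
Let $X \in \A$ and $-\sigma \le a < b \le \sigma$. The average of $\langle \tau_y X \rangle$ over $y \in [aN, bN]$ converges to a limit that depends on the admissible sequence only through $(v, u)$. The limit is zero if $X = [\alpha_n, X']$ with $X' \in \A$.
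\end{lem}

\begin{proof}
Put $m_y = \langle [\alpha_n, \tau_y X] \rangle$, and choose $|\vartheta_y| = 1$ with $\vartheta_y m_y = |m_y|$. Consider
\[
\sum_{|y| \le \sigma N} \ \sum_{|x| \le 2 \sigma N, \, x \ne y} \frac{\vartheta_y}{y - x} \big\langle [A_n (x), \tau_y X] \big\rangle.
\]
The expectation equals $m_y \textbf{1}_{x < y} + O(e^{-c|x - y|})$, so the sum is $\log N \sum_y |m_y| + O(N)$. On the other hand, we may center $A_n (x)$, whose variance is $O(\log N)$ by (\ref{rigid}). Then we apply Hilbert's inequality for vectors,
\[
\Big| \sum_{x \ne y} \frac{\langle \xi_x, \xi_y' \rangle}{y - x} \Big|^2 \le \pi^2 \sum_x \| \xi_x \|^2 \sum_y \| \xi_y' \|^2,
\]
to both terms of the commutator. This bounds the sum by $C N \sqrt{\log N}$. Hence $N^{-1} \sum_y |m_y| \to 0$, which proves the last claim.

It suffices to test stationarity on countably many $X$. So every subsequence has a further subsequence along which, for almost every $u' \in [-\sigma, \sigma]$, all limit states of $(v^N, x_N + \lfloor u' N \rfloor)$ are stationary. By Lemma \ref{stationary} and bounded convergence, the average tends to $(b - a)^{-1} \int_a^b \omega_{\Sigma (v, u + u')} (X) \, du'$.
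\end{proof}

\begin{prop}
\label{all}
Every limit state $\omega$ is stationary. Consequently, $\langle X \rangle \to \omega_\Sigma (X)$ for every $X$ in the norm closure of $\A$.
\end{prop}

\begin{proof}
Fix $X \in \A$, and put $m_n = \omega ([\alpha_n, X])$, so that $m_0 = 0$. For $n \ge 1$ we have $\langle [\alpha_n, X] \rangle = \sqrt{n} \langle \Psi_{(n)}, X \Psi \rangle$, and similarly for $-n$. By Bessel's inequality, $\sum_{n \ne 0} |m_n|^2 / |n| < \infty$. Thus the distributions
\[
F^\pm = \sum_n \kappa_n^{\pm 1/2} m_n e^{in\theta}
\]
lie in the Sobolev space of order $-1/2$. We claim that $F^-$ vanishes on $\{ \e_{v, u} < 0 \}$, and that $F^+$ vanishes on $\Sigma$.

The claim implies the proposition. Indeed, $F^+ - F^-$ is smooth, because $\kappa_n \to 1$ exponentially. So $F^-$ agrees with a bounded function away from the finitely many zeros of $\e_{v, u}$. A nonzero distribution with finite support does not lie in the Sobolev space of order $-1/2$. Hence $F^+$ and $F^-$ are bounded functions whose product vanishes. Therefore $\sum |m_n|^2 = \int F^+ \overline{F^-} = 0$.

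To prove the claim for $F^-$, let $w$ be a smooth real function supported in $\{ \e_{v, u} < 0 \}$. Decrease $\sigma$ so that $\e_{v, u'} < 0$ on the support of $w$ for $|u' - u| \le 3 \sigma$. Define the Hermitian operators
\[
A^w (x) = \sum_n \widehat{w}_{-n} \kappa_n^{-1/2} A_n (x),
\]
and let $\overline{A}$ be their average over $x \in [-\sigma N, -\sigma N / 2]$. Then $\langle [\overline{A}, X] \rangle \to \int w F^-$ along our subsequence. By the Cauchy-Schwarz inequality, it suffices to show that the variance $\sum_{\lambda \ne \varnothing} | \langle \Psi_\lambda, \overline{A} \Psi \rangle |^2$ tends to $0$. We show that its tail is uniformly small and that each term tends to $0$.

Since $H \Psi = 0$, we have
\[
2 \operatorname{Re} \langle A^w (x) \Psi, H A^w (y) \Psi \rangle = \big\langle [A^w (x), [H, A^w (y)]] \big\rangle,
\]
and the left side is symmetric in $x$ and $y$. Moreover, $[H, A_n (y)] = -n A_n (y) - \sum_{k \ne 0} \zeta_k \tau_y j_{-k, n}$. By (\ref{commutator}) and (\ref{twohalves}), the double commutator has norm at most $C + CN (1 + x - y)^{-2}$ when $x \ge y$. Averaging over $x$ and $y$ gives
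\[
\sum_\lambda |\lambda| \, | \langle \Psi_\lambda, \overline{A} \Psi \rangle |^2 \le C,
\]
which controls the tail.

For fixed $\lambda \ne \varnothing$, the coefficient $\langle \Psi_\lambda, \overline{A} \Psi \rangle$ is a constant multiple of $\langle [\alpha_{\lambda_1}, [\alpha_{\lambda_2}, \ldots, \overline{A}]] \rangle$. Now $[\alpha_k, \overline{A}]$ is an average of translates of a fixed element of $\A$, up to an arbitrarily small error in norm coming from truncating the Fourier series of $w$. The same truncation applies to the iterated commutators. So by Lemma \ref{most}, the coefficient tends to $0$ if $\lambda$ has at least two parts. Also, $\langle [\alpha_k, \overline{A}] \rangle$ tends to a limit $\varpi_k$ that depends only on $(v, u)$.

It remains to show that $\varpi_k = 0$ for $k \ge 1$. Let $z \in \{ 1, i \}$, and consider the vectors $\exp (h (z \alpha_{-k} - \overline{z} \alpha_k)) \Psi$ for $0 \le h \le \sqrt{N}$. Up to a phase, they arise from changing $v_k^N$ by $O(N^{-1/2})$. So any choice of $h = h_N$ gives an admissible sequence with the same $(v, u)$. The derivative in $h$ of the expectation of $\overline{A}$ therefore tends uniformly to $2 \operatorname{Re} (\overline{z} \varpi_k)$. But by (\ref{rigid}), this expectation is $O(\sqrt{\log N})$ throughout, since $w \e_+ = 0$ for all the relevant parameters. Hence $\varpi_k = 0$.

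For $F^+$, take $w$ supported in $\Sigma$, and use the average of $\sum_n \widehat{w}_{-n} \kappa_n^{1/2} B_n (x)$ over $x \in [\sigma N / 2, \sigma N]$. Since $B_n (x) = \alpha_n - A_n (x)$, the tail bound and the convergence of the commutators are unchanged. By (\ref{rigid}) and $w \e_- = 0$, the expectation is now a constant independent of $h$ plus $O(\sqrt{\log N})$. The same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
The restriction of $\omega_\Sigma$ to the diagonal operators is a point process. Proposition \ref{all}, applied to $X = \prod_{x \in T} J_0 (x)$, gives convergence of the correlation functions. Replacing $x_N$ by $x_N + 1$ shows translation invariance.

To find the density, take $v^N = v$. The average of $\rho_{N, v} (\{ x \})$ over $x_N \le x < x_N + \sqrt{N}$ tends to $\rho_\Sigma (\{ 0 \})$, by what we have just proved. By (\ref{height}) and Lemma \ref{sea}, it also tends to $\int_\Sigma \pi_\Sigma$.
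\end{proof}

\section{Plancherel Specializations}

In this section, let $W(z) = \exp (z \alpha_{-1} - \overline{z} \alpha_1)$. For the specialization $\mathrm{Pl}(N)$ we have $W = W(N)$.

\subsection{Proof of Theorem \ref{plancherel}}

The even functions that are nonincreasing on $[0, \pi]$ are preserved by $\e \mapsto \e_+$, by $\e \mapsto - \e_-$, and by $\mathcal{P}_r$. Iterating the contraction (\ref{dressed}) shows that $\e$ is the sum of $2 (1 - t) v_1 \cos \theta$ and such a function. Hence $\e' < 0$ on $(0, \pi)$. If $\e \ge 0$ everywhere, then $\e = 2 v_1 \cos \theta - u$, so $u \le -2 \kappa_1^{-1/2}$. If $\e \le 0$ everywhere, then $\e = 2 \kappa_1 v_1 \cos \theta - u$, so $u \ge 2 \kappa_1^{1/2}$. Thus, in the stated range, $\e$ has exactly two zeros $\pm \phi$, and both are simple.

The $(q,t)$-Plancherel measure is $\Phi_n (\lambda)^2$, where $\Phi_n = \alpha_{-1}^n | \varnothing \rangle / \sqrt{n!}$. By (\ref{heisenberg}), the nonnegative weights
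\[
(n + 1)^{-1/2} \, \Phi_{n + 1} (\lambda) \, \alpha_{-1} (\lambda, \mu) \, \Phi_n (\mu)
\]
couple the measures of sizes $n$ and $n + 1$. The entries of $\alpha_{-1}$ are bounded. By the Cauchy-Schwarz inequality, the added box therefore has any prescribed content with probability at most $C n^{-1/2}$; this is the argument of Vershik and Kerov \cite{VK} for the first row.

It follows that the functions $f_n (z) = \rho_{\lfloor n + z \sqrt{n} \rfloor} (x_n + T)$ are bounded and asymptotically Lipschitz. Let $f$ be a subsequential limit. Under $\mathrm{Pl}(\sqrt{n} + h)$, the size $|\lambda|$ is Poisson with mean $(\sqrt{n} + h)^2$. So Theorem \ref{measure} gives $\mathbb{E} f(2h + g) = \rho_\Sigma (T)$ for all real $h$, where $g$ is a standard Gaussian variable. Gaussian convolution is injective on bounded continuous functions, and so $f$ is the constant $\rho_\Sigma (T)$. \qed

\subsection{Proof of Theorem \ref{process}}

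Up to factors of $b_\lambda^{1/2}$ that telescope, the skew functions in the weight of the process are the entries of $e^{a_i \alpha_{-1}}$ and $e^{b_i \alpha_1}$. Define $y_i, r_i > 0$ by $y_i r_i = a_1 + \cdots + a_i$ and $y_i / r_i = b_i + \cdots + b_m$. Put $h_i = N \log (r_{i + 1} / r_i) \ge 0$. Both $h_i$ and $y_i - N$ converge as $N \to \infty$. Applying both sides to the vectors $e^{z \alpha_{-1}} | \varnothing \rangle$ shows that
\[
r_{i + 1}^{-D} e^{a_{i + 1} \alpha_{-1}} e^{b_i \alpha_1} r_i^D = \text{const} \cdot W(y_{i + 1}) e^{-h_i D / N} W(y_i)^*.
\]
Diagonal operators commute with $D$. Hence the probability in question equals
\begin{equation}
\label{multitime}
\big\langle X_m e^{-h_{m - 1} H / N} X_{m - 1} \cdots e^{-h_1 H / N} X_1 \big\rangle, \qquad X_i = W(y_i - N)^* \prod_{x \in T_i} J_0 (x) \, W(y_i - N).
\end{equation}
The constant is fixed by taking all $T_i$ empty.

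The operator $e^{-hH / N}$ is the average of $e^{izH / N}$ over a Cauchy variable $z$ of scale $h$, and $H \Psi = 0$. So (\ref{multitime}) is an average of expectations of products of operators $e^{izH / N} X_i e^{-izH / N}$. Up to a phase,
\[
e^{izH / N} = W \big( N (1 - e^{iz / N}) \big) e^{izD / N}.
\]
Let $\overline{\A}$ be the norm closure of $\A$. Conjugation by $e^{izD / N}$ tends strongly to the identity on $\overline{\A}$, since an element of $\A_\ell$ changes $D$ by at most $\ell^2$. By (\ref{pieces}), the generator of $W(z)$ is a spin chain Hamiltonian with exponentially decaying interactions. Hence conjugation by $W(z)$ preserves $\overline{\A}$ and is strongly continuous in $z$ (see Theorem 6.2.4 of \cite{BR}). So the products above converge in norm to elements of $\overline{\A}$ that do not depend on $x_N$. Proposition \ref{all} and bounded convergence complete the proof. \qed

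\end{document}
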